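\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qal}{\overline{\mathbb{Q}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\pt}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Uniform unlikely intersections on curves]{Uniform bounds for unlikely intersections on curves and canonical heights under homomorphisms}
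\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a curve of genus $g\geq2$ over $\Qal$, embedded in its Jacobian $J$, and let $\Gamma\subseteq J(\Qal)$ have finite rank $r$. Habegger and Pila proved that only finitely many points of $C$ lie in a $\Gamma$-translate of an algebraic subgroup of codimension at least $2$. We bound their number by $c(g)^{1+r}$, whatever the endomorphism ring of $J$. The only exceptions are certain ramified covers of curves of genus at least $2$, for which we lose a factor logarithmic in the Faltings height. We also prove, without exceptions, that a curve of geometric genus $g\geq2$ in any abelian variety has at most $c(g)^{1+r}$ points in a subgroup of rank $r$, independently of its degree. The proofs rest on a lower bound for canonical heights under homomorphisms that depends on their eigenvalues and not on their denominators.
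\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $C$ be a smooth, irreducible, projective curve of genus $g\geq2$ over $\Qal$, embedded in its Jacobian $J$ by means of a divisor of degree $1$. Let $\Gamma\subseteq J(\Qal)$ be a subgroup of finite rank $r=\dim_\Q\Gamma\otimes\Q$. We set $h(C)=\max\{1,h_F(J)\}$, where $h_F$ is the stable Faltings height. For an abelian variety $A$, we write $A^{[2]}$ for the union of its algebraic subgroups of codimension at least $2$.

A \emph{quotient} of $C$ is a non-constant morphism $\pi\colon C\to Z$ to a smooth projective curve of genus at least $2$; the identity is allowed. We call $C$ \emph{exceptional} if it has a ramified quotient such that the Jacobian of $Z$ admits a non-zero homomorphism to $\ker\pi_*$. There are no exceptional curves of genus $2$ or $3$, and in every genus they lie in a proper closed subset of the moduli space.

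The Zilber--Pink conjecture \cite{BMZ99,Zil02,Pin05} predicts that $C\cap(\Gamma+J^{[2]})$ is finite. This follows from a theorem of Habegger and Pila \cite{HP16}, which came after work of R\'emond and Viada \cite{RV03,Rem09}. A recent preprint of OpenAI \cite{Ope26} proves the conjecture for all subvarieties of a fixed abelian variety over $\Qal$, and gives no uniform bound.

Less is known when the abelian variety moves. For curves in abelian schemes, Barroero and Capuano \cite{BC20} treated the flat subgroup schemes and Ferrigno \cite{Fer26} treated the subgroups of CM fibers. Barroero, Capuano, Ge and Tropeano \cite{BCGT26} treated flat subgroup schemes and non-degenerate subvarieties of any dimension. The subgroups of the other fibers with extra endomorphisms are a basic obstacle: they do not extend to the family, so the height inequalities for families do not apply to them.

Stoll \cite{Sto19} observed that Pink's conjecture, applied to fibered powers of the universal curve, gives a bound for $\#(C\cap\Gamma)$ in terms of $g$ and $r$. Such a bound was proved by Dimitrov, Gao and Habegger \cite{DGH21} and K\"uhne \cite{Kuh21}; see also Yuan \cite{Yua21}. The same dimension count predicts a uniform bound for the larger set $C\cap(\Gamma+J^{[2]})$, and this involves every subgroup of every fiber. Dogra and Pandit \cite{DP26} bounded $\#(C\cap J^{[2]})$ in terms of a prime of good reduction, under hypotheses on $J$. We prove the following.

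\begin{theorem}\label{main}
For every $g\geq2$ there is a constant $c=c(g)$ with the following property. If $C$ is not exceptional, then
\[\#\big(C\cap(\Gamma+J^{[2]})\big)\leq c^{1+r}.\]
If $C$ is exceptional, this number is at most $c^{1+r}(1+\log h(C))$.
\end{theorem}

Neither bound depends on a field of definition or on $\End(J)$.

\begin{corollary}\label{cor}
Let $A$ be an abelian variety over $\Qal$ and let $X\subseteq A$ be an irreducible curve contained in no proper algebraic subgroup. Suppose that its normalization $C$ has genus $g\geq2$. Then $\#(X\cap A^{[2]})\leq c(g)^{1+\dim A}$ if $C$ is not exceptional. In general the same bound holds with the extra factor $1+\log h(C)$.
\end{corollary}

For one subgroup at a time there are no exceptions. This gives a new form of the uniform Mordell--Lang theorem.

\begin{theorem}\label{ML}
For every $g\geq2$ there is a constant $c=c(g)$ with the following property. Let $f\colon C\to A$ be a morphism from a smooth projective curve of genus $g$ to an abelian variety, over an algebraically closed field of characteristic $0$. Suppose that $f(C)$ is neither a point nor a translate of an elliptic curve. Then $\#f^{-1}(\Gamma)\leq c^{1+r}$ for every subgroup $\Gamma$ of $A$ of finite rank $r$.
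\end{theorem}

The bound of Gao, Ge and K\"uhne \cite{GGK26} for a curve in an abelian variety depends on the degree of the curve, which is not bounded in terms of its genus. Theorem \ref{ML} shows that the geometric genus alone bounds the number of torsion points. It also shows that a curve of genus $g$ over a number field $K$ satisfies
\[\#C(K)\leq c(g)^{1+\rk A(K)}\]
for \emph{every} quotient $A$ of its Jacobian over $K$ with $\dim A\geq2$.

\begin{remark}
Codimension $2$ cannot be lowered, since a map from $C$ onto an elliptic curve takes infinitely many torsion values. On the other hand, we expect the factor $1+\log h(C)$ to be unnecessary, but we are unable to remove it. Our constants are not explicit, and we do not prove Pink's conjecture for a curve in an abelian scheme.
\end{remark}

The proof works inside one Jacobian at a time and uses no o-minimality. A point $x\in C$ has images in the various quotients of $C$, and their heights may have very different sizes. We rescale $J$ accordingly. A subgroup relation for $x$ then becomes a point of a bounded set of dimension $O_g(1+r)$, and it suffices to show that few points share nearly the same rescaled relation (Proposition \ref{cluster}). If many do, and their heights are comparable, Dyson's lemma lets us treat their images at different scales as independent generic points (Proposition \ref{decouple}). If their heights are far apart, we use an inequality of Vojta type (Proposition \ref{vojta}).

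The separation into scales and the rescaling of subgroups are taken from \cite{Ope26}, where the abelian variety is fixed. That paper also combines small sections with index estimates at points of bounded height. The use of Dyson's lemma goes back to Vojta \cite{Voj91}, and a related strengthening of Vojta's inequality appears in \cite{BDK26}. The covering of the space of subgroups by small balls follows R\'emond and Viada.

The main new ingredient is a height bound. For a curve $Y$ with Jacobian $J_Y$, write $\pt{y}=y-K_Y/(2g_Y-2)$, and let $|\cdot|^2$ denote canonical heights. For $\phi\in\Hom(J_Y,A)\otimes\Q$, let $\nm\phi^2\geq\sigma(\phi)^2$ be the two largest eigenvalues of $\phi^\dagger\phi$. For a quotient $\pi\colon Y\to Z$, let $e_Z=\pi^*\pi_*/\deg\pi$. We call $\phi$ \emph{$\eps$-primitive} if
\[\nm\phi\leq1/\eps,\qquad \sigma(\phi)\geq\eps,\qquad \nm{\phi(1-e_Z)}\geq\eps\ \text{ for every quotient of degree at least }2.\]

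\begin{theorem}\label{gap}
For $g\geq2$ and $\eps>0$ there is $c=c(g,\eps)>0$ with the following property. Let $Y/\Qal$ be a curve of genus $g$, let $A$ be a polarized abelian variety, let $\phi\in\Hom(J_Y,A)\otimes\Q$ be $\eps$-primitive and let $\gamma\in A(\Qal)\otimes\Q$. Then
\[|\phi\pt y-\gamma|^2\geq c\,\big(h(Y)+|\gamma|^2\big)\]
for all but finitely many $y\in Y(\Qal)$.
\end{theorem}

The case $\phi=1$ follows from \cite{DGH21,Kuh21,Yua21}, and we reduce to it. The reduction uses the difference map, as in the work of Ullmo and Zhang \cite{Zha98}. In place of equidistribution, we compute the fixed part of a linear system of small sections on $Y\times Y$.

\subsubsection*{Notation}
We fix $g$. From now on a \emph{curve} is smooth, irreducible, projective, defined over $\Qal$, and has genus between $2$ and $g$. The constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on $g$ and on the constants in the hypotheses. Several statements concern sequences of data, whose index we omit. There, $o(\cdot)$ and $\to$ refer to this index and are uniform over the sets of points considered, and we pass to subsequences freely.

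\section{Preliminaries}

\subsection{Abelian varieties and their homomorphisms}
Each abelian variety $A$ carries an ample symmetric line bundle $L_A$. On a Jacobian it induces twice the canonical polarization, and on a product it is the product bundle. We write $A_\Q=A(\Qal)\otimes\Q$ and $|a|^2=\widehat h_{L_A}(a)$. This is a positive definite quadratic form on $A_\Q\otimes\R$.

Let $\Hom^0=\Hom\otimes\Q$ and $\End^0=\End\otimes\Q$, and let $\phi^\dagger$ be the adjoint of $\phi\in\Hom^0(A,A')$ for the polarizations. Traces, ranks and eigenvalues refer to Lie algebras. The eigenvalues of $\phi^\dagger\phi$ are non-negative and independent of the complex embedding. They are counted with multiplicity in the definition of $\sigma(\phi)$. By \cite[Section 7.3]{Fer26},
\[|\phi a|\leq\nm\phi\,|a|\qquad(a\in A_\Q).\]
A \emph{projector} is an element $e=e^\dagger=e^2$ of $\End^0(A)$.

\subsection{Curves and their quotients}
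For $y\in Y$ put $H_Y(y)=h(Y)+|\pt y|^2$. We identify a quotient $\pi\colon Y\to Z$ with a subfield of $\Qal(Y)$ and order quotients by inclusion. We set
\[y_Z=\pi(y),\qquad H_Z(y)=H_Z(y_Z),\qquad \iota_Z=\pi^*/\deg\pi,\qquad [y]_Z=\iota_Z\pt{y_Z}.\]
Then $e_Z=\iota_Z\pi_*$ is the projector onto $\pi^*J_Z$, and $|[y]_Z|^2=|\pt{y_Z}|^2/\deg\pi$. Let $h_W$ be the Weil height on $\PP^1$.

\begin{lemma}\label{machine}
Let $Y$ be a curve and let $Z,Z'$ be quotients of $Y$.
\begin{enumerate}[label=(\alph*)]
\item There is a finite morphism $t\colon Y\to\PP^1$ of degree $\ll1$, whose branch points have height $\ll h(Y)$, such that $H_Y(y)\asymp h(Y)+h_W(t(y))$. In particular, infinitely many $y$ satisfy $H_Y(y)\ll h(Y)$.
\item The curve $Y$ has $\ll1$ quotients. We have $h(Z)\ll h(Y)$, and $h(Z)\asymp h(Y)$ if $Y\to Z$ is \'etale. Moreover $H_Z(y)\ll H_Y(y)\ll h(Y)+H_Z(y)$.
\item If $Z'\leq Z$, then $e_{Z'}[y]_Z-[y]_{Z'}$ is independent of $y$ and has squared norm $\ll h(Z)$.
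\item If $Z'\not\leq Z$, then $\nm{e_{Z'}(1-e_Z)}\gg1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Weil heights on quasi-projective varieties satisfy $h\circ f\ll1+h$ for any morphism $f$, and $h\ll1+h\circ f$ if $f$ is quasi-finite. Let $\mathcal M$ be the moduli space of curves of genus $g_Y$ with level-$3$-structure. The Torelli map is quasi-finite, so Faltings' comparison of heights \cite{Fal83} gives $h(Y)\asymp1+h_{\mathcal M}(Y)$. The map $y\mapsto(2g_Y-2)y-K_Y$ is quasi-finite too. So the Silverman--Tate inequality \cite[Theorem A.1]{DGH21} shows that $H_Y(y)$ is comparable to $1$ plus a Weil height on the universal curve. Over each member of a finite stratification of $\mathcal M$, this curve has a finite map to $\PP^1$. This proves (a).

Quotient maps have bounded degree, so they form a family of finite type. By the theorem of de Franchis, this family is quasi-finite over the moduli space of the source. Its \'etale members are also quasi-finite over the moduli space of the target. The same comparisons give (b). In (c), independence of $y$ is clear, and the bound follows by evaluating at a point with $H_Z(y)\ll h(Z)$.

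For (d), the endomorphism $e_{Z'}(1-e_Z)$ has bounded denominator, so it suffices to show that it is non-zero. If it vanishes, every regular differential of $Z'$ comes from $Z$. The field $\Qal(Z')$ is generated by the ratios $u$ of regular differentials and the functions $du/\omega$, with $\omega$ regular. Hence $Z'\leq Z$.
\end{proof}

We fix a map $t$ as in (a) for every curve. We need the following consequence of \cite{DGH21,Kuh21}, which is contained in \cite[Theorem 1.1]{Yua21}.

\begin{theorem}\label{yuan}
There is $c=c(g)>0$ such that, for every curve $Y$ and every $x\in Y$, only finitely many $x'\in Y$ satisfy $|x'-x|^2\leq cH_Y(x)$.
\end{theorem}

\subsection{Adelic line bundles}
We use adelic $\Q$-line bundles in the sense of \cite{Zha95}. Heights and arithmetic intersection numbers are normalized by the degree of the ground field. A real number $\delta$ also denotes the trivial bundle with archimedean norms $e^{-\delta}$. We write $\ov A\preceq\ov B$ if $\ov B-\ov A$ is nef. Intersection numbers of nef bundles are non-negative, hence monotone for $\preceq$.

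Let $X=Y_1\times\dots\times Y_m$, $\phi_j\in\Hom^0(J_{Y_j},A)$ and $\gamma\in A_\Q$. For suitable $q\geq1$, the map $y\mapsto q(\sum\phi_j\pt{y_j}-\gamma)$ comes from a morphism $f\colon X\to A$. With the canonical metric, $q^{-2}f^*\ov L_A$ is nef and has height function
\[\Big|\sum\phi_j\pt{y_j}-\gamma\Big|^2.\]
We call it a \emph{quadratic bundle} with \emph{linear parts} $\phi_j$, and we denote it by its height function. Sums and positive rational multiples of quadratic bundles are quadratic: use a product as target. On a curve, $|\phi\pt y-\gamma|^2$ has degree $2\tr(\phi^\dagger\phi)$. The theorem of the cube gives $|u+v|^2\preceq2|u|^2+2|v|^2$. Also $|\phi\pt y|^2\preceq\lambda|\pt y|^2$ for rational $\lambda>\nm\phi^2$.

We use four known results. In (A1)--(A3), $\ov\xi$ and $\ov\xi'$ are nef bundles of positive degree on a curve, and $\ess$ is the essential minimum.

\begin{enumerate}[label=(A\arabic*)]
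\item Zhang's inequality \cite[Theorem 1.10]{Zha95} gives $\ess\ov\xi\leq\ov\xi^2/\deg\xi\leq2\ess\ov\xi$. By Lemma \ref{machine}(a), the bundle $|\pt y|^2$ on $Y$ therefore has self-intersection $\ll h(Y)$.
\item The arithmetic Hodge index theorem of Faltings and Hriljac, in the form of \cite{YZ17}, gives
\[\left|\frac{\xi}{\deg\xi}-\frac{\xi'}{\deg\xi'}\right|^2\leq-\left(\frac{\ov\xi}{\deg\xi}-\frac{\ov\xi'}{\deg\xi'}\right)^2\leq\frac{2\,\ov\xi\cdot\ov\xi'}{\deg\xi\deg\xi'}.\]
\item Let $\delta>0$. By arithmetic ampleness \cite[Theorem 1.8]{Zha95}, some multiple of $\ov\xi+\delta$ has a section of norm at most $1$ at all places whose divisor avoids a given finite set.
\item Let $\ov A,\ov B$ be nef on $X$, over a number field $K$, and suppose that $D=A-B$ is big. Put $I=\ov A^{m+1}-(m+1)\ov A^m\ov B$. The sections of $nD$ of norm at most $1$ at all finite places form a lattice of rank $[K:\Q]h^0(nD)$; we call them \emph{integral}. Let $\nm s$ be the largest archimedean supremum norm, and let $\lambda_1\leq\lambda_2\leq\cdots$ be the successive minima. Yuan's lower bound for the Euler characteristic \cite[Theorem 2.2]{Yua08} and Minkowski's second theorem give
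\[\limsup_{n}\frac{\sum_i\log\lambda_i}{[K:\Q]\,n^{m+1}}\leq-\frac{I}{(m+1)!},\qquad\text{hence}\qquad\limsup_n\frac{\log\lambda_1}{n}\leq-\frac{I}{(m+1)\vol D}.\]
Here $n$ runs through sufficiently divisible integers. Yuan's theorem is stated for ample models and passes to nef adelic bundles by uniform approximation.
\end{enumerate}

\subsection{Divisors on the square of a curve}
A $\Q$-divisor $E$ on $Y\times Y$ has degrees $a,b$ on the two rulings. Writing $E_x$ for its restriction to $\{x\}\times Y$, it induces $u_E\in\End^0(J_Y)$ with $u_E(x-x')=E_x-E_{x'}$. We have $E^2=2ab-2\tr(u_E^\dagger u_E)$. The formula
\[\nm E^2=a^2+b^2+2\tr(u_E^\dagger u_E)\]
defines a Euclidean norm on numerical classes, with $|E\cdot E'|\leq\nm E\nm{E'}$ and $\nm{u_E}\leq\nm E$. If $P^2\gg1$ and $\nm P\ll1$, then
\begin{equation}\label{hodge}
\nm E^2\ll\frac{2(P\cdot E)^2}{P^2}-E^2.
\end{equation}
Indeed, the two sides are equal when $P$ is the sum of the two rulings. The general case follows by applying an isometry of the intersection form of bounded norm.

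\section{Canonical height bounds under homomorphisms}
We prove Theorem \ref{gap}. Constants may depend on $\eps$. Put $\beta=\phi^\dagger\phi$, and consider the quadratic bundles
\[\ov\xi=|\phi\pt y-\gamma|^2\ \text{ on }Y,\qquad\ov M=|\phi(x-y)|^2\ \text{ on }Y\times Y.\]
The class $M$ has degree $\deg\xi=2\tr\beta\asymp1$ on both rulings, and $u_M=2\beta$. Thus $\nm M\ll1$ and
\[M^2=8\big((\tr\beta)^2-\tr\beta^2\big)\gg1.\]
Let $\Delta$ be the diagonal and $F$ the class of $\{x\}\times Y$. Note that $M\cdot\Delta=0$.

\begin{lemma}\label{nef}
There is a rational number $k>0$, depending only on $g$ and $\eps$, such that $k\leq\frac14\deg\xi$ and $P=M-k\big(\Delta+(2g_Y-2)F\big)$ is nef, with $P^2\gg1$ and $P\cdot\Delta=0$.
\end{lemma}
\begin{proof}
For small $k$, only nefness is not immediate. Suppose that $P\cdot E<0$ for an irreducible divisor $E$. Then $E\neq\Delta$, and $E$ is not a fiber. We have $0\leq M\cdot E\ll k\nm E$. For small $k$, \eqref{hodge} applied to $M$ gives $\nm E^2\ll-E^2$. By adjunction, $-E^2\leq2+K_{Y\times Y}\cdot E\ll\nm E$. Hence $\nm E\ll1$ and $M\cdot E\ll k$.

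The map $(x,y)\mapsto x-y$ induces a homomorphism $f$ from the Jacobian of the normalization of $E$ to $J_Y$. The endomorphism $w=ff^\dagger\in\End(J_Y)$ is positive semidefinite and satisfies
\[\tr w\ll\nm E\ll1,\qquad2\tr(\beta w)=M\cdot E\ll k.\]
Its characteristic polynomial on homology has integer coefficients, so its non-zero eigenvalues are $\gg1$. Let $B$ be the image of $f$ and let $e$ be the projector onto $B$. Then $\nm{\phi e}^2\leq\tr(\beta e)\ll k$. We choose $k$ so that $\nm{\phi e}<\eps$. Since $\sigma(\phi)\geq\eps$, it follows that $\dim J_Y/B\geq2$.

The image $X$ of $Y$ in $J_Y/B$ generates this abelian variety, so its stabilizer $G$ is finite. On $E$, the class of $x-y$ modulo $B$ is a constant. This constant lies in $G$, because $E$ dominates both factors. The normalization $Z$ of $X/G$ has genus at least $2$, and $\pi\colon Y\to Z$ identifies $x$ and $y$ for $(x,y)\in E$. So $\deg\pi\geq2$. The map $J_Y\to(J_Y/B)/G$ factors through $\pi_*$, so the identity component of $\ker\pi_*$ lies in $B$. Therefore $\nm{\phi(1-e_Z)}\leq\nm{\phi e}<\eps$, a contradiction.
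\end{proof}

Fix a real number $\mu>\ov\xi^2/\deg\xi$. By (A1), the set $S$ of points with $h_{\ov\xi}\leq\mu$ is infinite. Let $\ov\xi_1,\ov\xi_2$ be the two pull-backs of $\ov\xi$ to $Y\times Y$, and put
\[\ov D=\ov M-\frac{k(2g_Y-2)}{\deg\xi}\,\ov\xi_1.\]
Numerically, $D=P+k\Delta$.

\begin{lemma}\label{fixed}
There is $T\ll1$ with the following property. For large and sufficiently divisible $n$, the integral sections of $nD$ with $\nm s\leq e^{T\mu n}$ span a non-zero linear system whose fixed divisor is $n(k\Delta+E)$, with $E\geq0$ and $\nm E\leq k/2$.
\end{lemma}
\begin{proof}
We have $\ov M\preceq2\ov\xi_1+2\ov\xi_2$ and $(\ov\xi_1+\ov\xi_2)^3=6\deg\xi\cdot\ov\xi^2\ll\mu$. So the number $I$ in (A4) is at least $-O(\mu)$, and $\sum\log\lambda_i\leq O(\mu[K:\Q]n^3)$ for large $n$. Every non-zero section is non-zero at a point of $S\times S$, where $h_{\ov D}\leq h_{\ov M}\leq4\mu$. The product formula gives $\log\lambda_1\geq-4\mu n$. As $h^0(nD)\ll n^2$, at most $O([K:\Q]n^2/T)$ minima exceed $e^{T\mu n}$. Riemann--Roch for $P$ now shows that the $K$-span $W$ of our sections satisfies
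\[\dim W\geq\big(P^2-O(1/T)\big)n^2/2.\]

Since $(nD-j\Delta)\cdot\Delta=(nk-j)\Delta^2<0$ for $j<nk$, the fixed divisor of $W$ has the form $n(k\Delta+E)$ with $E\geq0$. The moving part is a nef line bundle $nQ$, of class $n(P-E)$, and $\nm Q\ll1$. Choose an effective divisor $G$, independent of $n$, with $G-K_{Y\times Y}$ ample. Kodaira vanishing gives
\[\dim W\leq h^0(nQ+G)=\chi(nQ+G)=Q^2n^2/2+O(n).\]
Thus $E\cdot P+E\cdot Q=P^2-Q^2\ll1/T$ for large $n$. Both terms on the left are non-negative, and $-E^2=E\cdot Q-E\cdot P$. So \eqref{hodge} gives $\nm E^2\ll1/T$, and we take $T$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Fix $n$ as in Lemma \ref{fixed}, and let $s_0,\dots,s_l$ be small sections spanning $W$. For all but finitely many $x\in S$, their restrictions to $\{x\}\times Y$ have common divisor exactly $n(kx+E_x)$. They define a morphism $Y\to\PP^l$. Let $n\ov Q_x$ be the pull-back of $\mathcal O(1)$ with the metric given by the maximum norm at all places. Then $\ov Q_x$ is nef, and
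\[Q_x=M_x-kx-E_x,\qquad\deg Q_x\geq\tfrac12\deg\xi.\]
The bound on the $s_i$ says that $\ov D_x+T\mu-\ov Q_x$ is effective. Also $\ov D_x\preceq\ov M_x$, and $\ov M_x\preceq2\ov\xi+2\mu$ up to numerical equivalence. Hence
\[\ov Q_x\cdot\ov\xi\leq(\ov M_x+T\mu)\cdot\ov\xi\ll\mu.\]
Let $x'$ be a second such point. The degree of $Q_x$ is independent of $x$, so (A2) gives $|Q_x-Q_{x'}|^2\ll\mu$. Moreover $|M_x-M_{x'}|^2=|2\beta(x-x')|^2\ll\mu$. Subtracting, we obtain
\[|(k+u_E)(x-x')|^2\ll\mu.\]
Since $\nm{u_E}\leq k/2$, we get $|x-x'|^2\ll\mu$ for infinitely many $x'$. Theorem \ref{yuan} gives $H_Y(x)\ll\mu$. As $|\gamma|\leq|\phi\pt x|+\sqrt\mu$, we have $h(Y)+|\gamma|^2\ll\mu$. Letting $\mu$ decrease, we find
\begin{equation}\label{selfint}
\ov\xi^2\gg h(Y)+|\gamma|^2,
\end{equation}
and (A1) concludes the proof.
\end{proof}

In a sequence, primitivity can be arranged by passing to a quotient.

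\begin{lemma}\label{primitive}
Consider a sequence of curves $C$ with Jacobians $J$, quotients $Z$, and homomorphisms $\phi=\phi e_Z\in\Hom^0(J,A)$ with $\nm\phi\ll1$ and $\sigma(\phi)\gg1$. Along a subsequence there are quotients $Y\leq Z$ such that $\nm{\phi(1-e_Y)}\to0$ and $\phi\iota_Y$ is $\eps$-primitive for a fixed $\eps>0$. Moreover $\phi[x]_Z=\phi[x]_Y+\gamma+o(|[x]_Z|)$, with $\gamma$ independent of $x$.
\end{lemma}
\begin{proof}
Among all subsequences and all $Y\leq Z$ with $\nm{\phi(1-e_Y)}\to0$, choose one with $Y$ of least genus. Then $\sigma(\phi\iota_Y)\gg1$. If primitivity failed for every $\eps$, a further subsequence would give $Y'<Y$ with $\nm{\phi(e_Y-e_{Y'})}\to0$, against minimality. The last claim follows from Lemma \ref{machine}(c).
\end{proof}

\section{The main estimate}
Let $X=Y_1\times\dots\times Y_m$, with $m\ll1$, and let $K_1,\dots,K_m$ be powers of $4$. Let $\ov D=\ov A-\ov B$, where $\ov A,\ov B$ are quadratic bundles whose $j$-th linear parts have norm $\ll K_j^{-1/2}$. The \emph{index} of a non-zero section at a point, for weights $(d_1,\dots,d_m)$, is the least value of $\sum i_j/d_j$ over the monomials in its Taylor expansion. For sections of $nD$ we use the weights $n/K_j$ unless stated otherwise.

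\subsection{Points of small index}
\begin{lemma}\label{liouville}
Let $y\in X$ satisfy $H_{Y_j}(y_j)\ll K_j$, and suppose that $t_j(y_j)$ is neither $\infty$ nor a branch point of $t_j$, for each $j$. Let $s$ be an integral section of $nD$ with $\log\nm s\leq n\tau$, whose index at $y$ is at most $\delta\leq1/2$. Then $h_{\ov D}(y)\geq-\tau-O(\sqrt\delta)$.
\end{lemma}
\begin{proof}
Expand $s$ in the coordinates $t_j-t_j(y_j)$, and choose a monomial that realizes the index, with exponents $i_j$. Its coefficient $\partial s$ is a non-zero element of the fiber of $nD$ at $y$, independent of the local frame. We estimate it at each place $v$ of a number field containing all the data.

Let $r_{j,v}$ be the minimum of $1$ and the distances from $t_j(y_j)$ to the finite branch points. At an archimedean place, $t_j$ has an inverse branch through $y_j$ on the open disc of radius $r_{j,v}$. By Dwork and Robba \cite{DR79}, the same holds at places above $p>\deg t_j$. For $p\leq\deg t_j$ it holds after multiplying $r_{j,v}$ by $|p|_v^{O(1)}$, which we do. Lemma \ref{machine}(a) gives
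\[\sum_v\log(1/r_{j,v})\ll K_j,\]
where places carry their usual normalized weights.

Let $v$ be finite, and pass to semistable models. An open disc in $Y_j$ maps into a single residue class of the N\'eron model of $J_{Y_j}$. On a residue class of an abelian variety, a canonical metric is a constant multiple of a model metric \cite[Chapter 11, \S5]{Lan83}. So $nD$ has a frame of constant norm on our polydisc. Cauchy's inequality gives $\nm{\partial s}_v\leq\prod r_{j,v}^{-i_j}$.

Let $v$ be archimedean. A differential of $L^2$-norm $1$ on $Y_j$ has integral $\ll\delta$ along any radius of the disc of radius $\delta r_{j,v}$. Hence this disc lifts to a ball of radius $\ll\delta$ in the Lie algebra of $J_{Y_j}$. Near any point of an abelian variety, the canonical metric has a frame of norm $\exp(-\frac\pi2H(w,w))$, where $w$ is the displacement and $H$ is the Hermitian form of the polarization. So $nD$ has a frame on the smaller polydisc whose norm has logarithm $O(n\delta^2)$. Cauchy's inequality gives
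\[\log\nm{\partial s}_v\leq n\tau+O(n\delta^2)+\sum_ji_j\log\frac1{\delta r_{j,v}}.\]
Finally, $nh_{\ov D}(y)=-\sum_v\log\nm{\partial s}_v$ and $\sum i_jK_j\leq\delta n$.
\end{proof}

We need two forms of Dyson's lemma. Let $V(\delta)$ be the volume of $\{u\in[0,1]^m:\sum u_j\leq\delta\}$.
\begin{enumerate}[label=(D\arabic*)]
\item (Esnault--Viehweg \cite{EV84}.) Let a non-zero polynomial have multidegree at most $(d_1,\dots,d_m)$, where $d_1\geq\dots\geq d_m$. Consider $N\geq2$ points of $\C^m$ whose $j$-th coordinates are distinct for each $j$. Its indices $\delta_1,\dots,\delta_N$ there, for the weights $d_j$, satisfy
\[\sum_lV(\delta_l)\leq\prod_j\Big(1+(N-2)\sum_{i>j}d_i/d_j\Big).\]
\item (Vojta \cite{Voj89}.) Let $E$ be an effective divisor on $Y\times Y$, of degrees $d_1,d_2>0$ on $Y\times\{y\}$ and $\{x\}\times Y$. Its index $\delta$ at any point, for the weights $(d_1,d_2)$, satisfies
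\[\min\{\delta,1\}^2\leq\frac{E^2}{d_1d_2}+(2g_Y-1)\frac{d_2}{d_1}.\]
\end{enumerate}

\subsection{Many points at the same scales}
In this subsection we consider a sequence of data with $m$ fixed and $K_j=o(K_{j+1})$. We are given sets $\Sigma\subseteq X$ with $\#\Sigma\to\infty$, such that each projection $\Sigma\to Y_j$ has fibers of size $\ll1$, and $H_{Y_j}(y_j)\ll K_j$ for $y\in\Sigma$.

\begin{lemma}\label{many}
If $D$ is big and $I$ is as in (A4), some $y\in\Sigma$ satisfies
\[h_{\ov D}(y)\geq\frac I{(m+1)\vol D}-o(1).\]
\end{lemma}
\begin{proof}
By (A4), there is a non-zero integral section $s$ of some $nD$ with $\frac1n\log\nm s\leq-I/((m+1)\vol D)+o(1)$. Fix $N$. Far enough in the sequence, we can choose $N$ points of $\Sigma$ at which, for each $j$, the values of $t_j$ are finite, distinct and not branch points. The push-forward of the divisor of $s$ under $\prod t_j$ is given by a polynomial of degree $\ll n/K_j$ in the $j$-th variable. Its index at the image of a chosen point is at least the index of $s$ at that point. The right-hand side of (D1) tends to $1$, so $s$ has index $\ll N^{-1/m}$ at one of the points. Apply Lemma \ref{liouville}, and let $N\to\infty$ slowly.
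\end{proof}

\begin{proposition}\label{decouple}
Let $\phi_j\in\Hom^0(J_{Y_j},A)$ satisfy $\nm{\phi_j}\ll1$, with $\phi_1$ $\eps$-primitive for a fixed $\eps$. Let $\gamma\in A_\Q$, and for $j\geq2$ let $Y_j'$ be a quotient of $Y_j$. Suppose that, for $y\in\Sigma$,
\[\Big|\sum_jK_j^{-1/2}\phi_j\pt{y_j}-\gamma\Big|=o(1)\qquad\text{and}\qquad H_{Y_j'}(y_j)=o(K_j)\quad(j\geq2).\]
Then:
\begin{enumerate}[label=(\alph*)]
\item $h(Y_1)=o(K_1)$;
\item for $j\geq2$, there are $\gamma_j\in A_\Q$ and infinitely many $z\in Y_j$ with $|\phi_j\pt z-\gamma_j|^2+H_{Y_j'}(z)=o(K_j)$;
\item if $m=1$, some $y\in\Sigma$ has $H_{Y_1}(y)=o(K_1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\ov L=|\sum K_j^{-1/2}\phi_j\pt{y_j}-\gamma|^2$. For $j\geq2$ let $\ov\xi_j=|[y_j]_{Y_j'}|^2$. Then $\deg\xi_j\asymp1$, and $\ov\xi_j^2\ll h(Y_j')=o(K_j)$ by (A1). The nef bundle $\ov A=\ov L+\sum_{j\geq2}\ov\xi_j/K_j$ has height $o(1)$ on $\Sigma$, and $A^m\asymp\prod K_j^{-1}$. Lemma \ref{many} gives $\ov A^{m+1}=o(\prod K_j^{-1})$. Expanding, we get
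\begin{equation}\label{mixed}
\ov L^2\cdot\ov\xi_2\cdots\ov\xi_m=o(1/K_1).
\end{equation}

Let $a_j\in(J_{Y_j})_\Q$ be the difference between $\xi_j/\deg\xi_j$ and the canonical class normalized to have degree $1$. Put $\ov\zeta_j=|\phi_j(\pt z-a_j)|^2+\ov\xi_j$ on $Y_j$. Choose $\delta>0$ tending to $0$ so fast that \eqref{mixed} remains true with each $\ov\xi_j$ replaced by $\ov\xi_j+\delta$. By (A3), a multiple of $\ov\xi_j+\delta$ has a section of norm at most $1$ whose divisor $E_j$ avoids the finitely many points with $h_{\ov\zeta_j}<\ess\ov\zeta_j-1$. Averages below are taken over the points of these divisors, with multiplicity. The average of $\pt z$ over $E_j$ is $a_j$. The average of $h_{\ov\xi_j}$ is at most $\ov\xi_j^2/\deg\xi_j+\delta=o(K_j)$.

For $z\in E_2\times\dots\times E_m$, put $\gamma(z)=\gamma-\sum_{j\geq2}K_j^{-1/2}\phi_j\pt{z_j}$. The restriction of $\ov L$ to $Y_1\times\{z\}$ is
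\[\ov L_z=K_1^{-1}\big|\phi_1\pt{y_1}-\sqrt{K_1}\,\gamma(z)\big|^2.\]
Compute \eqref{mixed} with the chosen sections. The local terms are non-negative, so the average of $\ov L_z^2$ is $o(1/K_1)$. By \eqref{selfint},
\[\ov L_z^2\gg K_1^{-2}\big(h(Y_1)+K_1|\gamma(z)|^2\big).\]
This proves (a), and shows that the average of $|\gamma(z)|^2$ is $o(1)$. The coordinates $z_j$ are independent, so this average is at least the sum of the averages of $|\phi_j(\pt{z_j}-a_j)|^2/K_j$. Hence the average of $h_{\ov\zeta_j}$ over $E_j$ is $o(K_j)$, and $\ess\ov\zeta_j=o(K_j)$. This proves (b).

If $m=1$, we have shown that $|\gamma|=o(1)$. So $|\phi_1\pt y|^2=o(K_1)$ on $\Sigma$. Put $\lambda=\tr(\phi_1^\dagger\phi_1)/(2g_{Y_1})\asymp1$, and apply Lemma \ref{many} to
\[\ov D=K_1^{-1}|\phi_1\pt y|^2-\lambda K_1^{-1}|\pt y|^2.\]
Here $\deg D\asymp1/K_1$, and $I\geq-O(h(Y_1)/K_1^2)$ by (A1). By (a), some $y\in\Sigma$ has $h_{\ov D}(y)\geq-o(1)$. This proves (c).
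\end{proof}

\subsection{Two points at distant scales}
\begin{proposition}\label{vojta}
Consider a sequence of curves $Y$, points $y_1,y_2\in Y$, and $\phi\in\Hom^0(J_Y,A)$ with $\nm\phi\ll1$ and $\sigma(\phi)\gg1$. Suppose that $|\pt{y_i}|^2\asymp K_i$, $h(Y)=o(K_1)$ and $K_1=o(K_2)$. Then $\big|\phi\big(K_1^{-1/2}\pt{y_1}-K_2^{-1/2}\pt{y_2}\big)\big|$ does not tend to $0$.
\end{proposition}
\begin{proof}
Put $\beta=\phi^\dagger\phi$ and fix a small $\theta>0$. Since $(\tr\beta)^2-\tr\beta^2\gg1$, there is a rational $\lambda\asymp1$ with
\[\tr\beta-\lambda g_Y>0,\qquad\theta\leq(\tr\beta-\lambda g_Y)^2-\tr\beta^2\leq2\theta.\]
The implied constants in this proof are independent of $\theta$. On $Y\times Y$ consider
\[\ov D=\big|\phi\big(K_1^{-1/2}\pt{z_1}-K_2^{-1/2}\pt{z_2}\big)\big|^2-\lambda\big(|\pt{z_1}|^2/K_1+|\pt{z_2}|^2/K_2\big).\]
Its degrees on the rulings are $2(\tr\beta-\lambda g_Y)/K_i\asymp1/K_i$, and $D^2\asymp\theta/(K_1K_2)$. So $D$ is big and $\vol D\geq D^2$. Both terms of $\ov D$ are $\preceq$ a bounded multiple of $|\pt{z_1}|^2/K_1+|\pt{z_2}|^2/K_2$. By (A1), $I\geq-O(h(Y)/(K_1^2K_2))$. Thus (A4) gives a non-zero integral section of some $nD$ with
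\[\tfrac1n\log\nm s\leq O\big(h(Y)/(\theta K_1)\big)=o(1).\]
By (D2), its index at $(y_1,y_2)$ is eventually $\ll\sqrt\theta$. By Lemma \ref{machine}(a), $t(y_i)$ is eventually neither $\infty$ nor a branch point. Lemma \ref{liouville} gives $h_{\ov D}(y_1,y_2)\geq-O(\theta^{1/4})-o(1)$. The second term of $\ov D$ has height $\gg1$ at $(y_1,y_2)$, so the claim follows for small $\theta$.
\end{proof}

\section{Towers of quotients}
Consider a sequence of curves $C$ with Jacobians $J$. A \emph{tower} consists of quotients $Z_0<Z_1<\dots<Z_m$ of $C$ and powers $K_1,\dots,K_m$ of $4$, with $K_i=o(K_{i+1})$, such that for $1\leq i\leq m$
\begin{equation}\label{tower}
h(Z_i)\ll K_i,\qquad h(Y)\gg K_i\ \text{ for every quotient }Y>Z_{i-1}\text{ of }C.
\end{equation}
Put $q_i=e_{Z_i}-e_{Z_{i-1}}$. The next lemma says that many points of small height on $Z_0$ cannot share a relation among the upper levels.

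\begin{lemma}\label{upper}
Given a tower, let $\Sigma\subseteq C$ satisfy $\#\Sigma\to\infty$ and $H_{Z_0}(x)=o(K_1)$ for $x\in\Sigma$. Let $\phi_i=\phi_iq_i\in\Hom^0(J,A)$ have norm $\ll1$, and suppose that, for some $\gamma\in A_\Q$,
\[\Big|\sum_{i=1}^mK_i^{-1/2}\phi_i[x]_{Z_i}-\gamma\Big|=o(1)\qquad(x\in\Sigma).\]
Then $\nm{\phi_i}\to0$ for every $i$.
\end{lemma}
\begin{proof}
Lemma \ref{machine}(b) gives $H_{Z_i}(x)\ll K_i$ on $\Sigma$. Suppose the claim fails. After passing to a subsequence, let $l$ be such that $\nm{\phi_l}\gg1$ and $\nm{\phi_i}\to0$ for $i<l$. The terms with $i<l$ are $o(1)$. Replacing the tower by its part starting at $Z_{l-1}$, we may assume $l=1$.

Let $\psi=(\phi_1,e_{Z_0})\in\Hom^0(J,A\times J)$. Then $\psi=\psi e_{Z_1}$, and $\sigma(\psi)\geq1$ because $Z_0$ has genus at least $2$. By Lemma \ref{machine}(c), $K_1^{-1/2}e_{Z_0}[x]_{Z_1}$ is within $o(1)$ of a constant. So our relation holds in $A\times J$, with $\psi$ in place of $\phi_1$, with $(\phi_i,0)$ in place of $\phi_i$ for $i\geq2$, and with a new $\gamma$.

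Apply Lemma \ref{primitive} to $\psi$, obtaining $Y\leq Z_1$. We may replace $\psi[x]_{Z_1}$ by $\psi[x]_Y$ in the relation, changing $\gamma$ again. Proposition \ref{decouple}(a) applies to the images of $\Sigma$ in $Y\times Z_2\times\dots\times Z_m$, with the quotients $Z_i\to Z_{i-1}$. It gives $h(Y)=o(K_1)$.

On the other hand, $\nm{e_{Z_0}(1-e_Y)}\to0$, so $Y\geq Z_0$ by Lemma \ref{machine}(d). Also $Y\neq Z_0$, because $\phi_1(1-e_{Z_0})=\phi_1$ does not tend to $0$. This contradicts \eqref{tower}.
\end{proof}

\section{Proof of the main theorems}

\subsection{Rescaling}
For each quotient $Y_1$ of $C$, fix a chain $Y_1<Y_2<\dots<Y_k=C$ as follows: $Y_{j+1}$ has the least height $h$ among the quotients of $C$ that are $>Y_j$. Then $h(Y_2)\leq h(Y_3)\leq\cdots$. Put $p_1=e_{Y_1}$, and $p_j=e_{Y_j}-e_{Y_{j-1}}$ for $j\geq2$. These are mutually orthogonal projectors with sum $1$.

For $x\in C$, let $\eta(x)$ be the minimum of $H_Y(x)$ over all quotients $Y$. Choose a quotient $Y_1$ attaining it, and call it the \emph{base} of $x$. Let $R_j(x)$ be the least power of $4$ that is at least $\max\{h(Y_j),\eta(x)\}$. Then
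\[\eta(x)\asymp R_1(x)\leq R_2(x)\leq\dots\leq R_k(x),\]
and $H_{Y_j}(x)\ll R_j(x)$ by Lemma \ref{machine}(b). Define
\[S_x=\sum_jR_j(x)^{-1/2}p_j\in\End^0(J),\qquad v(x)=\sum_jp_j[x]_{Y_j},\qquad w(x)=S_xv(x).\]
We have $|w(x)|\ll1$. By Lemma \ref{machine}(c), $v(x)-\pt x$ depends only on the base. For an abelian subvariety $B\subseteq J$, let $\beta_{x,B}$ be the projector with kernel $S_xB$. Its rank is the codimension of $B$.

\begin{proposition}\label{cluster}
There are $\eps>0$ and $N$, depending only on $g$, with the following property. Let $\Sigma\subseteq C$ be a set of points with the same base, $\beta\in\End^0(J)$ a projector of rank at least $2$, and $\gamma\in J_\Q$. Suppose that
\begin{equation}\label{rel}
|\beta w(x)-\gamma|\leq\eps\qquad(x\in\Sigma).
\end{equation}
Then $\#\Sigma\leq N$ in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $R_1$ is constant on $\Sigma$;
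\item $\eta(x)\geq h(Y_j)$ for all $j$ and all $x\in\Sigma$;
\item $C$ is not exceptional;
\item there is an abelian subvariety $B$ with $\nm{\beta_{x,B}-\beta}\leq\eps$ for all $x\in\Sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
In each case we argue by contradiction, with a sequence in which $\eps\to0$ and $\#\Sigma\to\infty$. We may assume that $k$ is fixed.

\smallskip
\emph{Case} (i). All the $R_j$ are constant on $\Sigma$. We may assume that each ratio $R_{j+1}/R_j$ is bounded or tends to infinity. Cut $\{1,\dots,k\}$ into consecutive blocks at the unbounded ratios. For the $i$-th block, $1\leq i\leq m$, let $Z_i$ be its last curve and $K_i$ its first value $R_j$. Put
\[q_i=\sum_jp_j,\qquad\psi_i=\sum_j(K_i/R_j)^{1/2}p_j,\]
where $j$ runs over the block. Then $\nm{\psi_i}\leq1$, and $\nm{\chi q_i}\ll\nm{\chi\psi_i}$ for every homomorphism $\chi$. With $\phi_i=\beta\psi_i$, Lemma \ref{machine}(c) turns \eqref{rel} into
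\begin{equation}\label{blocks}
\Big|\sum_{i=1}^mK_i^{-1/2}\phi_i[x]_{Z_i}-\gamma'\Big|=o(1)\qquad(x\in\Sigma).
\end{equation}
For $i\geq2$, the first curve $Y_j$ of the $i$-th block has $h(Y_j)\asymp K_i$, and it has least height among the quotients $>Z_{i-1}$. So $Z_1<\dots<Z_m$ is a tower with scales $K_2,\dots,K_m$. Also $H_{Z_i}(x)\ll K_i$ on $\Sigma$ for all $i$.

Suppose first that $\sigma(\phi_1)\to0$. Choose rational numbers $\delta\to0$ with $\delta>0$ and $\sigma(\phi_1)^2=o(\delta)$, and put $\theta=\delta(\delta+\phi_1\phi_1^\dagger)^{-1}$. Then $\nm\theta\leq1$ and $\nm{\theta\phi_1}\leq\sqrt\delta$. At most one eigenvalue of $\phi_1\phi_1^\dagger$ exceeds $\sigma(\phi_1)^2$, and $\beta$ has rank at least $2$. Hence $\nm{\theta\beta}\to1$. Apply $\theta$ to \eqref{blocks}. The first term becomes $o(1)$, so Lemma \ref{upper} gives $\nm{\theta\phi_i}\to0$ for $i\geq2$. Thus $\nm{\theta\beta q_i}\to0$ for all $i$. This is impossible, since $\sum q_i=1$.

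We may therefore assume $\sigma(\phi_1)\gg1$. By Lemma \ref{primitive}, we can replace $Z_1$ in \eqref{blocks} by a quotient $Y$ for which $\phi_1\iota_Y$ is primitive, changing $\gamma'$. Apply Proposition \ref{decouple}(b) on $Y\times Z_2\times\dots\times Z_m$. For $i\geq2$, it gives infinitely many points of $Z_i$ whose lifts to $C$ satisfy the hypotheses of Lemma \ref{upper} for the tower $Z_{i-1}<Z_i$ and the homomorphism $\phi_i$. Hence $\nm{\phi_i}\to0$ for $i\geq2$, and these terms can be dropped from \eqref{blocks}. Now Proposition \ref{decouple}(c) gives $x\in\Sigma$ with $H_Y(x)=o(K_1)$. This contradicts $H_Y(x)\geq\eta(x)\asymp K_1$.

\smallskip
\emph{Cases} (ii)--(iv). By (i), the number of values of $R_1$ on $\Sigma$ tends to infinity. These values are powers of $4$, and the numbers $h(Y_j)$ cut the line into at most $k+1$ intervals. So we can shrink $\Sigma$, keeping $\#\Sigma\to\infty$, to arrange two things. First, the ratio of any two values of $R_1$, the larger over the smaller, tends to infinity, and distinct points have distinct values. Second, there is $l\geq1$ such that, for $x\in\Sigma$,
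\[h(Y_j)=o(R_1(x))\quad(j\leq l),\qquad R_1(x)=o(h(Y_j))\quad(j>l).\]
Put $Z=Y_l$ and $e=e_Z$. Then
\[S_x=R_1(x)^{-1/2}e+\sum_{j>l}R_j^{-1/2}p_j,\]
and the $R_j$ with $j>l$ are independent of $x$. Fix $x,x'\in\Sigma$ with $R_1(x)=o(R_1(x'))$.

We claim that $\nm{\beta e-e\beta}\to0$. This is clear if $l=k$, which covers case (ii). Suppose $l<k$. Then $h(Z)=o(h(C))$, so $C\to Z$ is ramified, by Lemma \ref{machine}(b). In case (iii), there are no non-zero homomorphisms between the images of $e$ and $1-e$, so $e$ is central. In case (iv), $S_{x'}=(1-e+\rho e)S_x$ with $\rho\to0$. Therefore
\[\beta_{x',B}(1-e+\rho e)(1-\beta_{x,B})=0,\]
and so $\nm{\beta e(1-\beta)}\to0$. Taking adjoints proves the claim.

Applying $1-e$ and $e$ to \eqref{rel}, we now obtain, uniformly for $z\in\Sigma$,
\[|\beta(1-e)w(z)-(1-e)\gamma|=o(1),\qquad|\beta ew(z)-e\gamma|=o(1).\]
Group the indices $j>l$ into blocks as in case (i). This gives a tower starting at $Z$, and $H_Z(z)\ll R_1(z)$ is negligible compared with its first scale. Lemma \ref{upper}, applied to the first relation, gives $\nm{\beta(1-e)}\to0$. Hence $\phi=\beta\iota_Z$ satisfies $\sigma(\phi)\gg1$.

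By Lemma \ref{machine}(b) and (c), $ev(z)-[z]_Z$ has squared norm $\ll h(Z)=o(R_1(z))$. So the second relation reads
\[\big|R_1(z)^{-1/2}\phi\pt{z_Z}-e\gamma\big|=o(1).\]
Finally $\eta(z)\leq H_Z(z)\ll R_1(z)$, so $|\pt{z_Z}|^2\asymp R_1(z)$. Subtracting the relations for $z=x$ and $z=x'$ contradicts Proposition \ref{vojta}.
\end{proof}

\subsection{Counting}
\begin{proof}[Proof of Theorem \ref{main}]
Let $D_0$ be the divisor defining the embedding. There are $\ll1$ quotients, so it suffices to count the points with a given base. Let $V\subseteq J_\Q$ be the $\End^0(J)$-module generated by $\Gamma$ and by the constant $v(x)-(x-D_0)$. Since $\dim\End^0(J)\leq4g^2$, we have $\dim_\Q V\leq4g^2(r+1)$.

If $x\in C\cap(\Gamma+J^{[2]})$, then $v(x)\in V+B_\Q$ for an abelian subvariety $B=B(x)$ of codimension at least $2$. Put $\beta_x=\beta_{x,B}$. As $\beta_xS_x$ vanishes on $B_\Q$, the vector $\gamma_x=\beta_xw(x)$ lies in $V$, and $|\gamma_x|\ll1$. The pairs $(\beta_x,\gamma_x)$ thus lie in a ball of radius $\ll1$ in a normed real vector space of dimension at most $4g^2(r+2)$.

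Let $\eps$ and $N$ be as in Proposition \ref{cluster}. By the usual volume argument, we can split our points into at most $c_1(g)^{1+r}$ classes, in each of which the pairs $(\beta_x,\gamma_x)$ are within a small fixed multiple of $\eps$ of each other. Let $(\beta,\gamma)$ be the pair of one member of a class. Since $|w(x)|\ll1$, we can arrange that the whole class satisfies \eqref{rel} and $\nm{\beta_x-\beta}\leq\eps$.

If $C$ is not exceptional, each class has at most $N$ points, by (iii). In general, at most $N$ points of a class have $\eta(x)\geq\max_jh(Y_j)$, by (ii). At the other points $R_1(x)\ll h(C)$, so $R_1$ takes $\ll1+\log h(C)$ values. By (i), each value occurs at most $N$ times in the class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ML}]
Suppose first that the ground field is $\Qal$. We may assume that $f(x_0)\in\Gamma$ for some $x_0$. Write $f(x)=f(x_0)+\phi(x-x_0)$ with $\phi\in\Hom(J,A)$. By hypothesis, the identity component $B$ of $\ker\phi$ has codimension at least $2$. Lift a $\Q$-basis of $(\Gamma\cap\phi(J))\otimes\Q$ to $J$. This gives a subgroup $\Gamma'$ of rank at most $r$ such that $x-x_0\in\Gamma'\otimes\Q+B_\Q$ whenever $f(x)\in\Gamma$. Repeat the previous proof with $B(x)=B$ for all $x$. Each class has at most $N$ points, by (iv).

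Over a general field, take a finite subset of $f^{-1}(\Gamma)$. Spread out $C$, $A$, $f$ and these points over a finitely generated $\Qal$-algebra. Specialize at a closed point where $C$ remains smooth and the points remain distinct. The dimension of $\phi(J)$ is unchanged, and the rank of the group generated by the images of the points does not increase. So the bound over $\Qal$ applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Write the map $C\to X\subseteq A$ as $f(x)=a+\phi(x-x_0)$. Let $\Gamma$ be the division hull of $\Hom(A,J)a$; its rank is at most $4g\dim A$. If $f(x)\in A^{[2]}$, there is a surjective homomorphism $\psi\colon A\to A'$ with $\dim A'\geq2$ and $\psi f(x)=0$.

The homomorphism $\psi\phi$ is surjective. Otherwise, composing $\psi$ with the quotient by $\psi\phi(J)$ would give a non-zero homomorphism vanishing on $X$. Choose $\chi\in\Hom^0(A',J)$ with $\psi\phi\chi=1$. Then $\psi\phi(x-x_0+\chi\psi a)=0$ in $A'_\Q$, so $x-x_0\in\Gamma+J^{[2]}$. Theorem \ref{main} now gives the result.
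\end{proof}

\begin{thebibliography}{BCGT26}
\bibitem[BC20]{BC20} F. Barroero and L. Capuano, \emph{Unlikely intersections in families of abelian varieties and the polynomial Pell equation}, Proc. Lond. Math. Soc. 120 (2020).
\bibitem[BCGT26]{BCGT26} F. Barroero, L. Capuano, T. Ge and F. Tropeano, \emph{Degeneracy loci and unlikely intersections in abelian schemes}, arXiv:2610.06518.
\bibitem[BDK26]{BDK26} F. Barroero, G. A. Dill and L. K\"uhne, \emph{Intersecting a curve in an abelian variety with multiples of another curve}, arXiv:2610.10212.
\bibitem[BMZ99]{BMZ99} E. Bombieri, D. Masser and U. Zannier, \emph{Intersecting a curve with algebraic subgroups of multiplicative groups}, Int. Math. Res. Not. (1999).
\bibitem[DGH21]{DGH21} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).
\bibitem[DP26]{DP26} N. Dogra and S. Pandit, \emph{A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.
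\bibitem[DR79]{DR79} B. Dwork and P. Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. 256 (1979).
\bibitem[EV84]{EV84} H. Esnault and E. Viehweg, \emph{Dyson's lemma for polynomials in several variables (and the theorem of Roth)}, Invent. Math. 78 (1984).
\bibitem[Fal83]{Fal83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[Fer26]{Fer26} L. Ferrigno, \emph{Unlikely intersections with CM abelian varieties in a family and explicit bounds for canonical heights under endomorphisms}, arXiv:2601.05919.
\bibitem[GGK26]{GGK26} Z. Gao, T. Ge and L. K\"uhne, \emph{The uniform Mordell--Lang conjecture}, Publ. Math. IH\'ES (2026).
\bibitem[HP16]{HP16} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem[K\"uh21]{Kuh21} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.06272.
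\bibitem[Lan83]{Lan83} S. Lang, \emph{Fundamentals of Diophantine Geometry}, Springer, 1983.
\bibitem[Ope26]{Ope26} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026, github.com/openai/math.
\bibitem[Pin05]{Pin05} R. Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.
\bibitem[R\'em09]{Rem09} G. R\'emond, \emph{Intersection de sous-groupes et de sous-vari\'et\'es III}, Comment. Math. Helv. 84 (2009).
\bibitem[RV03]{RV03} G. R\'emond and E. Viada, \emph{Probl\`eme de Mordell--Lang modulo certaines sous-vari\'et\'es ab\'eliennes}, Int. Math. Res. Not. (2003).
\bibitem[Sto19]{Sto19} M. Stoll, \emph{Uniform bounds for the number of rational points on hyperelliptic curves of small Mordell--Weil rank}, J. Eur. Math. Soc. 21 (2019).
\bibitem[Voj89]{Voj89} P. Vojta, \emph{Dyson's lemma for products of two curves of arbitrary genus}, Invent. Math. 98 (1989).
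\bibitem[Voj91]{Voj91} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).
\bibitem[Yua08]{Yua08} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).
\bibitem[Yua21]{Yua21} X. Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.
\bibitem[YZ17]{YZ17} X. Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).
\bibitem[Zha95]{Zha95} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
\bibitem[Zha98]{Zha98} S.-W. Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. 147 (1998).
\bibitem[Zil02]{Zil02} B. Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. 65 (2002).
\end{thebibliography}

\end{document}
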